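\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\om}{\omega}

\title{Orbit equivalence of purely infinite Cantor systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a minimal, purely infinite action of a countable group on the Cantor set is orbit equivalent to tail equivalence on the full $2$-shift if and only if its orbit relation embeds continuously into $E_0$. As a consequence, all free minimal actions with finite dynamic asymptotic dimension and no invariant probability measure lie in a single orbit equivalence class. The same class contains every free minimal amenable action of a non-abelian free group of finite rank, and every finite product of irreducible shifts of finite type.
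\end{abstract}

\maketitle

\section{Introduction}

Two actions of countable groups on the Cantor set are \emph{orbit equivalent} if some homeomorphism carries the orbits of one onto the orbits of the other. For minimal actions of $\Z^d$, this relation is governed by homology. Giordano, Putnam and Skau (\cite{GPS95}, for $d=1$) and Giordano, Matui, Putnam and Skau (\cite{GMPS}) showed that a complete invariant is the ordered group $H_0$ modulo infinitesimals, with its order unit. Equivalently, two such actions are orbit equivalent exactly when a homeomorphism matches their invariant probability measures.

Matui's HK and AH conjectures (\cite{Mat16}) ask how much more the homology groups see. In \cite{Sca}, Scarparo used odometers with non-trivial isotropy to show that they need not recover K-theory. The conjectures were modelled on two kinds of minimal groupoids, the almost finite and the purely infinite ones (see \cite{ET} for the dichotomy between them in the amenable case). On the purely infinite side, homology is a strong invariant for \emph{continuous} orbit equivalence. For example, it enters the classification of shifts of finite type (\cite{MM}) and of their products (\cite{Mat16}). As far as we know, however, the classification up to orbit equivalence has had no counterpart on that side. The method of \cite{GMPS} is to find an orbit equivalence with an AF relation, and this is impossible when there is no invariant measure.

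Here we show that, on the purely infinite side, orbit equivalence forgets everything except hyperfiniteness. Let $E_0$ be eventual equality on $2^\N$. Let $E_t$ be tail equivalence, so that $xE_ty$ if $\sigma^mx=\sigma^ny$ for some $m,n$, where $\sigma$ is the shift. This is the orbit relation of the Cuntz groupoid and of Thompson's group $V$.

\begin{theorem*}
A purely infinite action of a countable group on the Cantor set is orbit equivalent to $E_t$ if and only if its orbit relation embeds continuously into $E_0$.
\end{theorem*}

No assumption is made on the group or on the isotropy. We verify the embedding condition in several cases, and conclude that all of the following are orbit equivalent to one another:
\begin{itemize}
\item free minimal actions with finite dynamic asymptotic dimension and no invariant probability measure;
\item free minimal amenable actions of non-abelian free groups of finite rank;
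\item finite products of irreducible shifts of finite type, including the boundary actions of these free groups and the standard actions of the Brin--Thompson groups $nV$;
\item products of Scarparo's dihedral odometers with such shifts, some of which violate the HK conjecture.
\end{itemize}

The theorem is the topological version of the result of Dougherty, Jackson and Kechris (\cite{DJK}) that every non-smooth, compressible, hyperfinite Borel equivalence relation is isomorphic to $E_t$. Modulo meager sets, uniqueness is due to Sullivan, Weiss and Wright (\cite{SWW}). Continuous embeddings into $E_0$ were studied by Boykin and Jackson (\cite{BJ}) and by Gao and Jackson (\cite{GJ}). We do not decide which amenable actions admit such an embedding, and we prove nothing new about orbit equivalence in the presence of an invariant measure.

The proof compares every system with one model, a skew product of the shift with the dyadic odometer. Cutting the odometer at a point gives an AF subrelation of the model, and we use two different cuts. With the first, we embed the model into the given relation so that the two differ only along a compact set. This set can be made null for the second AF subrelation, inside which the difference is absorbed. The last step follows the scheme of the absorption theorems of \cite{GPS04}, \cite{Mat08} and \cite{MR}. We prove the version that we need, in which the compact set is not assumed to be \'etale.

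Section \ref{pre} fixes notation and introduces the model. Section \ref{emb} embeds the model into an arbitrary purely infinite system, and Section \ref{uni} proves uniqueness. Shifts and odometers are treated in Section \ref{sft}, and free actions in Section \ref{free}.

\section{Preliminaries}\label{pre}

\subsection{Purely infinite actions}

All groups are countable, and all actions are on Cantor sets, each with a fixed metric. Minimal ample groupoids are included through the actions of their topological full groups. Given an equivalence relation $R$ on $X$ and $Y\subset X$, we write $R[Y]$ for the saturation of $Y$ and $R|_Y$ for the restriction. For a homeomorphism $h$, we put $h(R):=(h\times h)(R)$.

We say that $R$ \emph{embeds into $E_0$} if there is a continuous injection $\phi\colon X\to2^\N$ such that $(x,y)\in R$ if and only if $(\phi(x),\phi(y))\in E_0$. This property passes to closed subsets and to finite products. In place of $2^\N$ we may use the subsets of any countable set, modulo finite symmetric difference.

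An action $\G\curvearrowright X$ is \emph{purely infinite} if, for every non-empty clopen $V\subset X$, there are a clopen partition $X=\bigsqcup_{i=1}^n U_i$ and $g_i\in\G$ such that the sets $g_iU_i$ are disjoint subsets of $V$. Such an action is minimal, and the definition agrees with that of \cite[Proposition 4.11]{Mat15}. We use it only through the next lemma, whose proof is a device from \cite{GW}.

\begin{lemma}\label{gw}
Let $R$ be the orbit relation of a purely infinite action. For any non-empty clopen sets $U$ and $V$, there is a homeomorphism $U\to V$ whose graph is contained in $R$.
\end{lemma}

\begin{proof}
Fix $x\in U$ and $y\in V$ in the same orbit, and let $U_0:=U$ and $V_0:=V$. Suppose that $n$ is even and that we have clopen neighborhoods $U_n$ of $x$ and $V_n$ of $y$. Choose a clopen neighborhood $U_{n+1}\subset U_n$ of $x$ with diameter less than $1/(n+1)$. There is a homeomorphism with graph in $R$ from $U_n\setminus U_{n+1}$ onto a clopen subset of $V_n\setminus\{y\}$. Let $V_{n+1}$ be the rest of $V_n$. For odd $n$, exchange the roles of the two sides. The maps obtained, together with $x\mapsto y$, form the required homeomorphism.
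\end{proof}

\subsection{AF equivalence relations}

We recall some standard facts from \cite[Section 3]{GPS04}. A \emph{CEER} in an \'etale equivalence relation is a compact open subrelation $F$ containing the diagonal. Its topology is the product topology. A \emph{tower partition} for $F$ is a finite clopen partition whose members, called \emph{levels}, are grouped into \emph{towers}, so that each $F$-class consists of one point from each level of one tower. Then $F$ induces a homeomorphism, called a \emph{tower map}, between any two levels of a tower. Given CEERs $F_1\subset\dots\subset F_n$, there are arbitrarily fine partitions which are tower partitions for all of them.

A relation $B$ is \emph{AF} if it is an increasing union of CEERs $F_n$. It is then tail equivalence on the path space of a Bratteli diagram. Sending a path to its set of edges shows that $B$ embeds into $E_0$.

Any weak$^*$ limit of uniform measures on $F_n$-classes, as $n\to\infty$, is $B$-invariant. Hence every non-empty closed invariant set carries an invariant probability measure. Moreover, if $U$ is clopen and $\mu(U)<\varepsilon$ for every invariant probability measure $\mu$, then $U$ has density less than $\varepsilon$ in every $F_n$-class for large $n$. A closed set is \emph{$B$-null} if it is null for every invariant probability measure. By Dini's theorem, such a set has clopen neighborhoods of uniformly small measure.

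\subsection{A skew product with an odometer}

Let $\Omega:=\varprojlim\Z/2^n\Z$ and $X_0:=2^\N\times\Omega$. We write $\om(p)$ for the second coordinate of $p\in X_0$. Define
\[
T(x,\om):=(\sigma x,\om+1),\qquad R_0:=\{(p,q):T^ip=T^jq\text{ for some }i,j\geq0\}.
\]
Since $T$ is a local homeomorphism without periodic points, $R_0$ is an \'etale equivalence relation. Its restriction to each \emph{fiber} $2^\N\times\{\om\}$ is $E_0$.

For a finite word $w$, let $s_w(x,\om):=(wx,\om-|w|)$. This is an inverse branch of $T^{|w|}$. Given $\om\in\Omega$ and a non-empty open $V\subset X_0$, there are arbitrarily long words $w$ such that
\begin{equation}\label{room}
s_w(2^\N\times\Omega')\subset V\quad\text{for some neighborhood $\Omega'$ of $\om$.}
\end{equation}

The coordinates of a pair in $R_0$ are $\om$ and $\om+j$, in some order, with $j\geq0$. We say that the pair \emph{crosses} the points $\om,\dots,\om+j-1$. For $c\in\Omega$, let $B_c$ be the set of pairs in $R_0$ which do not cross $c$, and let $M_c:=2^\N\times(c+\Z)$. Then $B_c$ is an open subrelation of $R_0$, and it agrees with $R_0$ outside $M_c$.

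For a non-empty clopen $C\subset\Omega$, let $t(p)$ be the least $t\geq0$ with $\om(p)+t\in C$, and define the CEER
\[
F(C,n):=\{(p,q):T^{t(p)+n}p=T^{t(q)+n}q\}.
\]
It grows when $C$ shrinks or $n$ increases. Its pairs cross no point of $C$. Conversely, if $T^ip=T^jq$ and $(p,q)$ crosses no point of $C$, then $(p,q)\in F(C,n)$ for $n\geq\max(i,j)$.

\begin{lemma}\label{model}
For each $c\in\Omega$, the relation $B_c$ is AF and minimal, and every closed set disjoint from $M_c$ is $B_c$-null.
\end{lemma}

\begin{proof}
We have $B_c=\bigcup_mF(c+2^m\Omega,m)$. Each class is dense, because it contains an entire $E_0$-class in each fiber over a forward or backward orbit of the odometer. If $Y$ is disjoint from $M_c$, the $2^m$ sets $s_w(Y)$ with $|w|=m$ are disjoint, and each $s_w|_Y$ has graph in $B_c$. Thus $Y$ has measure at most $2^{-m}$.
\end{proof}

We will use the CEERs
\[
P(m):=F(2^m\Omega,m)\ \subset\ F(m):=F(2^m\Omega\setminus2^{m+1}\Omega,m).
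\]
The $P(m)$ increase to $B_0$. The $F(m)$ are not nested, but every pair in $R_0$ lies in $F(m)$ for all large $m$.

From now on, we fix $a\in\Omega\setminus\Z$. Thus $M_a$ and $M_0$ are disjoint meager sets.

\section{Embedding the model}\label{emb}

In the next two lemmas, $R$ is the orbit relation of a purely infinite action on $X_0$, and all CEERs are taken in $R_0$.

\begin{lemma}\label{enlarge}
Let $G\subset F$ be CEERs with $G\subset R$. There are homeomorphisms $u$ of $X_0$, arbitrarily close to the identity, such that $u(G)=G$ and $F\subset u^{-1}(R)$.
\end{lemma}

\begin{proof}
Take a fine tower partition for $G$ and $F$. In an $F$-tower, choose one level $D_0,\dots,D_n$ from each of its $G$-towers, and let $\lambda_i\colon D_0\to D_i$ be the tower maps. By Lemma \ref{gw}, there are homeomorphisms $\kappa_i\colon D_0\to D_i$ with graph in $R$, and we take $\kappa_0=\mathrm{id}$. Put $u:=\kappa_i\lambda_i^{-1}$ on $D_i$. Do this in every $F$-tower, and extend $u$ so that it commutes with the tower maps of $G$. Then $u$ preserves $G$ and every level. For $x\in D_0$, we have $(ux,u\lambda_ix)=(x,\kappa_ix)\in R$. Hence $u(F)\subset R$.
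\end{proof}

The second lemma makes a group element follow $B_0$ near a fiber in $M_a$. As in \cite{SWW}, this is done by looking at the element on very small open sets. These are then inflated by a change of coordinates.

\begin{lemma}\label{absorb}
Suppose that $P:=P(m)\subset R$. Let $g$ be a homeomorphism of $X_0$ with graph in $R$, let $W\subset M_a$ be a fiber, and let $S\subset M_0$ be compact. There are a homeomorphism $u$, arbitrarily close to the identity, a clopen set $N\supset W$ and a CEER $P'$ such that:
\begin{enumerate}
\item $u(P)=P$ and $P\subset P'\subset B_0\cap u^{-1}(R)$;
\item $(p,u^{-1}gu(p))\in P'$ for every $p\in N$;
\item for all $p$ in a neighborhood of $S$, $u(p)=p$ and $P'[p]=P[p]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $[0^m]$ denote the cylinder of sequences beginning with $m$ zeros. The clopen set $D:=[0^m]\times2^m\Omega$ meets each $P$-class once. Let $\pi\colon X_0\to D$ be the corresponding retraction. All $P$-classes have the same size, so there are homeomorphisms $\lambda_1,\dots,\lambda_r$ from $D$ onto clopen sets partitioning $X_0$, with $\pi\lambda_i=\mathrm{id}$. Put $\gamma_0:=\mathrm{id}_D$ and $\gamma_i:=\pi g\lambda_i$. These are local homeomorphisms $D\to D$ with graph in $R$.

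The set $\pi(W)$ lies in one fiber of $M_a$. Partition it into small non-empty compact sets $W_1,\dots,W_s$. Choose, in turn, points $b_l\in D$ close to $W_l$ such that, for all $i$ and $j$:
\begin{itemize}
\item $\gamma_i(b_l)\notin M_0\cup M_a$;
\item $\gamma_i(b_l)\neq\gamma_j(b_{l'})$ for $l'<l$;
\item if $\gamma_i(b_l)=\gamma_j(b_l)$, then $\gamma_i=\gamma_j$ near $b_l$.
\end{itemize}
Each condition excludes only a meager set.

To each point $z=\gamma_i(b_l)$ we attach a map $\beta_z$. If $z=b_l$, let $\beta_z$ be the identity. Otherwise, use \eqref{room} to find a map $\beta_z=s_w$ which sends $W_l$ into a small neighborhood of $z$ in $D$. We take words of positive, pairwise distinct lengths. Then the sets $\beta_z(W_l)$ are disjoint subsets of $M_a$, and $\beta_z|_{W_l}$ has graph in $B_0$.

Now choose clopen neighborhoods $N_l\subset D$ of $W_l$ and $O_l\subset D$ of $b_l$, so small that the following hold. Each $\gamma_i|_{O_l}$ is injective and depends only on $z=\gamma_i(b_l)$. Each $\beta_z|_{N_l}$ has graph in $B_0$. The sets $\beta_z(N_l)$ and $\gamma_i(O_l)$, one of each kind for each $z$, are pairwise disjoint subsets of $D\setminus\pi(S)$.

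Choose any homeomorphisms $\varphi_l\colon N_l\to O_l$. Let $v$ be the involution of $D$ which exchanges $\beta_z(x)$ with $\gamma_i\varphi_l(x)$, for $x\in N_l$ and $z=\gamma_i(b_l)$, and fixes all other points. Both exchanged points are close to $z$, so $v$ is close to the identity. Since $v=\varphi_l$ on $N_l$, we get
\begin{equation}\label{conj}
v\gamma_iv(x)=\beta_z(x)\qquad\text{for }x\in N_l,\ z=\gamma_i(b_l).
\end{equation}

Define $u$ by $u\lambda_i=\lambda_iv$. Let $N:=\pi^{-1}(\bigcup_lN_l)$, and let $P'$ be generated by $P$ and the graphs of the maps $\beta_z|_{N_l}$. By the disjointness above, $P'$ is a CEER and (3) holds. By \eqref{conj}, these graphs lie in $u^{-1}(R)$, which gives (1). Finally, if $p=\lambda_i(x)$ with $x\in N_l$, then $\pi(u^{-1}gu(p))=v\gamma_iv(x)=\beta_z(x)$, which gives (2).
\end{proof}

\begin{proposition}\label{embed}
Let $\G\curvearrowright X$ be a purely infinite action with orbit relation $R$. There is a homeomorphism $h\colon X_0\to X$ such that $R_0\subset h^{-1}(R)$ and, for each $g\in\G$, we have $(p,h^{-1}gh(p))\in R_0$ for all $p$ in an open set containing $M_a$.
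\end{proposition}

\begin{proof}
Enumerate the pairs $(g,W)$, where $g\in\G$ and $W$ is a fiber in $M_a$. We will construct homeomorphisms $h_j\colon X_0\to X$, with $h_{j+1}=h_ju_j$, and CEERs $G_j$ such that:
\begin{enumerate}
\item[(a)] $u_j(G_j)=G_j$ and $G_j\subset h_j^{-1}(R)$;
\item[(b)] every pair in $R_0$ lies in $G_j$ for all large $j$;
\item[(c)] for each $(g,W)$, there are an index $j$, a clopen set $N\supset W$ and a CEER $P'\subset\bigcap_{i\geq j}G_i$ such that $(p,h_j^{-1}gh_j(p))\in P'$ for $p\in N$.
\end{enumerate}

Lemma \ref{enlarge}, with $G$ the diagonal, gives $h_1$ with $F(1)\subset h_1^{-1}(R)$. Suppose that $j$ is odd and $F(m)\subset h_j^{-1}(R)$, and let $(g,W)$ be the next pair on the list. Put $S:=F(m)[2^\N\times\{0\}]$. This is a compact subset of $M_0$, and every pair in $F(m)\setminus B_0$ lies in $F(m)|_S$.

Apply Lemma \ref{absorb} to $h_j^{-1}(R)$, $h_j^{-1}gh_j$, $W$ and $S$, obtaining $u_j$, $N$ and $P'$. Let $U$ be an $F(m)$-saturated clopen neighborhood of $S$ on which part (3) of that lemma holds, and put
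\[
G_j:=P(m)\cup F(m)|_U.
\]
Then (a) holds for $j$, and $P'\cup F(m)|_U$ is a CEER contained in $h_{j+1}^{-1}(R)$.

Choose $m'>m$ so large that $P'\subset P(m')$ and $F(m)|_S\subset F(m')$. The first inclusion is possible by compactness. The second is possible because the pairs in $F(m)|_S$ cross only finitely many points in total. Put
\[
G_{j+1}:=(P'\cup F(m)|_U)\cap F(m').
\]
Lemma \ref{enlarge} gives $u_{j+1}$ with $u_{j+1}(G_{j+1})=G_{j+1}$ and $F(m')\subset h_{j+2}^{-1}(R)$. We continue with $m'$ in place of $m$.

Both $G_j$ and $G_{j+1}$ contain $P(m)\cup F(m)|_S$, which gives (b). The relation $P'$ lies in $G_{j+1}$ and in $P(m')$, hence in all later $G_i$. This gives (c), with the index $j+1$.

At each step, we take $u_j$ so close to the identity that the $h_j$ and their inverses converge uniformly. Let $h$ be the limit. We also require:
\begin{enumerate}
\item[(d)] $u_j$ preserves all the sets $N$ chosen earlier, and all the relations $G_j\cap H$, where $H$ is one of the CEERs $G_i$ or $P'$ chosen earlier.
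\end{enumerate}
This is possible because $G_j\cap H$ is clopen in $G_j$. (For odd $j$, the relation $G_j$ is only known after $u_j$. But it agrees with $P(m)$ outside $U$, and $u_j$ is the identity on $U$, so it suffices to preserve $P(m)\cap H$.)

Let $v_j:=h_j^{-1}h=\lim_lu_j\cdots u_l$. Take $(p,q)\in R_0$, and $j$ such that $(p,q)\in G_i$ for all $i\geq j$. By (d), each $u_l$ preserves $G_j\cap\dots\cap G_l$. Applying $u_l,u_{l-1},\dots,u_j$ in turn, we see that $u_j\cdots u_l$ sends $(p,q)$ into $G_j$. Since $G_j$ is closed, $(v_jp,v_jq)\in G_j$. Hence $(hp,hq)\in R$ by (a).

Finally, take $j$, $N$ and $P'$ as in (c). By (d), $v_j$ preserves $N$ and $P'$. Therefore $(p,h^{-1}gh(p))\in P'\subset R_0$ for $p\in N$.
\end{proof}

\section{The uniqueness theorem}\label{uni}

A closed set is \emph{sparse} for an equivalence relation if it meets each class at most once (terminology from \cite{MR}). We first show that any null set can be made sparse, by a Voronoi construction.

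\begin{lemma}\label{split}
Let $B$ be a minimal AF relation on $X$, and let $Y$ be a non-empty closed $B$-null set. There is a minimal AF relation $A$, open in $B$, such that $Y$ is sparse for $A$, $A[Y]=B[Y]$, and $A$ agrees with $B$ outside $B[Y]$.
\end{lemma}

\begin{proof}
We choose CEERs $F_0\subset F_1\subset\cdots$ exhausting $B$, with $F_0$ the diagonal, and clopen sets $X=U_0\supset U_1\supset\cdots$ with intersection $Y$. Let $b$ bound the size of the $F_n$-classes. Take $U_{n+1}$ of measure less than $1/(2b)$ for every invariant probability measure. Then take $F_{n+1}$ so large that the density of $U_{n+1}$ in each of its classes is positive and less than $1/(2b)$. Each $F_{n+1}$-class now contains more $F_n$-classes disjoint from $U_{n+1}$ than points of $U_{n+1}$.

Define a retraction $r_n\colon X\to U_{n+1}$ as follows. For $x\notin U_{n+1}$, let $k\leq n+1$ be least such that $F_k[x]$ meets $U_{n+1}$. Send the whole class $F_{k-1}[x]$ to one point of $F_k[x]\cap U_{n+1}$. By the count above, we can arrange that every point of $U_{n+1}$ receives an entire $F_n$-class. We make these choices level by level, in a tower partition for $F_1,\dots,F_{n+1}$ in which $U_{n+1}$ is a union of levels.

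Let $\pi_n:=r_{n-1}\cdots r_0\colon X\to U_n$. The relations $A_n:=\{(x,y):\pi_n(x)=\pi_n(y)\}$ are increasing CEERs. Let $A$ be their union. Since each $\pi_n$ fixes $Y$ pointwise, $Y$ is sparse for $A$. By induction on $n$,
\begin{equation}\label{near}
\pi_n(x)\in F_k[x]\quad\text{whenever $F_k[x]$ meets $U_n$.}
\end{equation}

If $F_k[x]$ meets $Y$, then $\pi_n(x)$ lies in the finite set $F_k[x]\cap U_n$ for all $n$. Hence $\pi_n(x)\in Y$ for large $n$, and $A[Y]=B[Y]$. If $F_k[x]$ misses $Y$, let $n$ be the last index for which it meets $U_n$. By \eqref{near}, $\pi_n$ maps $F_k[x]$ into itself, and $r_n$ is constant on this class. Hence $F_k[x]\subset A[x]$, and $A$ agrees with $B$ outside $B[Y]$.

Each $y\in Y$ receives under $r_n$ an $F_n$-class not containing $y$, and this class meets $U_n$. So $A_{n+1}[y]\neq A_n[y]$, and $A[y]$ is infinite. Since $Y$ is sparse, every $A$-invariant probability measure vanishes on $Y$, and hence on $A[Y]$. Such a measure is therefore $B$-invariant, and has full support. It follows that $A$ is minimal.
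\end{proof}

The next lemma is a relative form of the extension results in \cite[Lemma 4.15]{GPS04} and \cite{MR}. The proof is Krieger's back-and-forth argument (\cite{Kr}).

\begin{lemma}\label{extend}
Let $A$ be a minimal AF relation on $X$, let $Y$ be sparse for $A$, and let $M$ be an $A$-invariant $F_\sigma$ set disjoint from $Y$. Every homeomorphism $\theta$ of $Y$ extends to a homeomorphism $h$ of $X$ such that $h(A)=A$ and $h(x)\in A[x]$ for all $x\in M$.
\end{lemma}

\begin{proof}
Let $[[A]]$ be the topological full group of $A$. We begin with a basic move. Fix a CEER $F$ with a tower partition, a sparse set $Y'$ disjoint from $M$, a compact set $L\subset M$ and $\varepsilon>0$. Let $\psi\colon Y'\to X$ be continuous, with $\psi(y)$ in the same level as $y$. We claim that some involution $u\in[[A]]$ preserves $F$ and every level, fixes $L$ pointwise, and satisfies $d(u(y),\psi(y))<\varepsilon$ on $Y'$.

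By minimality and compactness, there is a map $y\mapsto y^*$ on $Y'$, given by finitely many bisections of $A$, such that $y^*\neq y$ lies in the level of $y$ and within $\varepsilon$ of $\psi(y)$. Since $Y'$ is sparse, the $F$-classes of all the points $y$ and $y^*$ are pairwise disjoint. They are also disjoint from $L$. Both facts persist when the bisections are applied to a small clopen neighborhood of $Y'$. Exchange this neighborhood with its image, and extend along the tower maps. This proves the claim.

Write $M$ as an increasing union of compact sets $L_k$. We construct $h_k\in[[A]]$ and increasing CEERs $F_k$ with tower partitions $\mathcal P_k$, where $\mathcal P_{k+1}$ refines $\mathcal P_k$ and is also a tower partition for $F_k$, such that:
\begin{enumerate}
\item $y$ and $h_k^{-1}\theta(y)$ lie in the same level of $\mathcal P_k$, for $y\in Y$;
\item $h_{k+1}=h_ku$, where $u$ is given by the claim for $(F_k,\mathcal P_k)$ and $L_k$.
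\end{enumerate}
Start with the identity, the diagonal and the trivial partition.

For even $k$, choose $(F_{k+1},\mathcal P_{k+1})$ as large and as fine as desired. Apply the claim with $Y'=h_k^{-1}(Y)$, $\psi=\theta^{-1}h_k$ and small $\varepsilon$. Then $u h_k^{-1}\theta(y)$ is close to $y$, and (1) holds for $k+1$.

For odd $k$, choose an extension $(F',\mathcal P')$ of $h_k(F_k,\mathcal P_k)$, as large and as fine as desired. Apply the claim with $Y'=Y$, $\psi=h_k^{-1}\theta$ and small $\varepsilon$, so that $h_ku(y)$ and $\theta(y)$ lie in the same level of $\mathcal P'$. Put $(F_{k+1},\mathcal P_{k+1}):=h_{k+1}^{-1}(F',\mathcal P')$.

We can thus arrange that $\bigcup_kF_k=\bigcup_kh_k(F_k)=A$, and that the meshes of $\mathcal P_k$ and $h_k(\mathcal P_k)$ tend to $0$. By (2), the $h_k$ converge to a homeomorphism $h$ with $h(F_k)=h_k(F_k)$ and $h=h_k$ on $L_k$. By (1), $h$ extends $\theta$.
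\end{proof}

\begin{theorem}\label{main}
Let $R$ be the orbit relation of a purely infinite action $\G\curvearrowright X$. If $R$ embeds into $E_0$, then $R$ is orbit equivalent to $R_0$.
\end{theorem}

\begin{proof}
By Proposition \ref{embed}, we may assume that $X=X_0$ and $R_0\subset R$, and that for each $g\in\G$ there is a compact set $D_g$, disjoint from $M_a$, outside which $(p,gp)\in R_0$.

Enumerate $\G$ as $g_1,g_2,\dots$ and fix $p_*\notin M_a$. By \eqref{room}, $D_{g_n}$ is a finite union of compact sets, each of which is sent by some $s_w$ into the ball of radius $1/n$ around $p_*$. Let $Z$ consist of $p_*$ and all of these images. Then $Z$ is compact and disjoint from $M_a$, and $R_0[Z]$ contains every $D_g$. Hence
\begin{equation}\label{off}
R[p]=R_0[p]\quad\text{for all }p\notin R_0[Z].
\end{equation}
Both $R|_Z$ and $R_0|_Z=B_a|_Z$ embed into $E_0$.

The compact set $\om(Z)$ misses the dense set $a+\Z$, so it is nowhere dense. By the Baire category theorem, there is a convergent sequence $\om_n\to\om_\infty$ such that the cosets $\om_n+\Z$, $1\leq n\leq\infty$, are pairwise distinct and miss $\om(Z)\cup\{a\}$. Choose compact sets $Y_n\subset[0^n]\times\{\om_n\}$ such that, up to homeomorphism, $R_0|_{Y_n}$ is $R|_Z$ for odd $n$ and is $R_0|_Z$ for even $n$. Put
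\[
Y:=Z\cup\bigcup_{n\geq1}Y_n\cup\{(0^\infty,\om_\infty)\}.
\]
This set is compact and disjoint from $M_a$. By \eqref{off}, points in different pieces of $Y$ are not $R$-equivalent, and $R$ agrees with $R_0$ on each $Y_n$. Shift the pieces along the chain
\[
\cdots\to Y_4\to Y_2\to Z\to Y_1\to Y_3\to\cdots
\]
and fix the limit point. This gives a homeomorphism $\theta$ of $Y$ with $\theta(R|_Y)=R_0|_Y$.

By Lemma \ref{model}, $Y$ is $B_a$-null. Let $A\subset B_a$ be given by Lemma \ref{split}, and let $h$ be the extension of $\theta$ given by Lemma \ref{extend} for $M=M_a$. Partition $X_0$ into $M_a$, the set $A[Y]=R_0[Y]$, and the rest. Each part is invariant under $h$, $R_0$ and $R$.

On $M_a$, the relations $R$ and $R_0$ coincide, and $h$ preserves each class. On the third part, $R=R_0=A$. On $A[Y]$, every $A$-class contains exactly one point of $Y$, so $R$ and $R_0$ are determined by their restrictions to $Y$. Since $h(A)=A$ and $h(R|_Y)=R_0|_Y$, we conclude that $h(R)=R_0$.
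\end{proof}

\section{Shifts of finite type and odometers}\label{sft}

The following criterion allows for isotropy.

\begin{lemma}\label{crit}
Let $R$ be the orbit relation of an action $\G\curvearrowright X$. Suppose that there are maps $c_k\colon X\to\G$, $k\geq1$, each with finite range and locally constant outside a finite set, such that the maps $\pi_k(x):=c_k(x)x$ are continuous. If $(x,y)\in R$ implies that $\pi_k(x)=\pi_k(y)$ for all large $k$, then $R$ embeds into $E_0$.
\end{lemma}

\begin{proof}
Put $c_0:=e$. Let $K_k$ be the range of $c_k$, and let $Q_k$ be the finite set of $K_k$-translates of the discontinuities of $c_{k+1}$. Let $\mathcal V_k$ be the disjoint union of two families of clopen subsets of $X$. The first is a finite partition of $X$ which separates the points of $Q_k$. The second is a countable partition of $X\setminus Q_k$ into sets $V$ such that, for each $g\in K_k$, the set $g^{-1}V$ has diameter less than $1/(k+1)$ and $c_{k+1}$ is constant on it. Define
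\[
\psi(x):=\{(k,V):k\geq0,\ V\in\mathcal V_k,\ \pi_k(x)\in V\}.
\]
This is a continuous map into the subsets of a countable set. If $(x,y)\in R$, then $\psi(x)\triangle\psi(y)$ is finite.

Suppose that $\psi(x)=\psi(y)$ and $c_k(x)=c_k(y)=g$. If $gx\in Q_k$, then $gy\in Q_k$ by the second family, and $x=y$ by the first. Otherwise, $d(x,y)<1/(k+1)$ and $c_{k+1}(x)=c_{k+1}(y)$. By induction on $k$, we get $x=y$. So $\psi$ is injective.

Now let $\phi(x):=\bigsqcup_{k\geq0}\psi(\pi_k(x))$, which is again continuous and injective. If $(x,y)\in R$, then $\phi(x)\triangle\phi(y)$ is finite. Otherwise, $\pi_k(x)\neq\pi_k(y)$ for every $k$, so $\phi(x)$ and $\phi(y)$ differ in every summand.
\end{proof}

The next result is a one-sided analogue of the theorem of \cite{BJ} on the two-sided shift.

\begin{proposition}\label{tail}
The relation $E_t$ embeds into $E_0$.
\end{proposition}

\begin{proof}
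Call a closed set $Y\subset2^\N$ \emph{good} if the least $t\geq0$ with $\sigma^tx\in Y$ is bounded and locally constant outside a finite set, and the resulting first entrance map $2^\N\to Y$ is continuous.

Let $Y$ be good, and let $f\colon Y\to Y$ be the first return map. It is continuous and at most $b$-to-one for some $b$, and its set $P$ of fixed points is finite. Choose a clopen neighborhood $O\subset Y\setminus P$ of $f^{-1}(P)\setminus P$ with $f(O)\cap O=\emptyset$.

Write $Y\setminus(P\cup O)$ as a countable disjoint union of compact open sets, each disjoint from its image under $f$. Color these sets in turn with the colors $1,\dots,b+2$, so that $x$ and $f(x)$ never get the same color. At each point at most $b+1$ colors are forbidden, and each color is forbidden on a closed set. So the coloring $\chi$ can be taken locally constant. Give $O$ the color $b+3$, and let
\[
C:=\{x\in Y\setminus(P\cup O):\chi(x)<\chi(f(x))\}.
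\]

The set $C$ is clopen in $Y\setminus P$. Until an orbit reaches $P$, its colors increase while it stays in $C$ and decrease while it stays outside $C$. So every orbit enters each of the closed sets $C\cup P$ and $Y\setminus C$ in bounded time. The entrance time under $f$ is locally constant, except at the finitely many points which enter at a point of $P$. Points near such a point enter no earlier and at most boundedly later, hence close to that fixed point. Therefore $C\cup P$ and $Y\setminus C$ are both good.

Start with $Y_1:=2^\N$. Let $C_k$ and $P_k$ be the sets associated to $Y_k$, and put $Y_{k+1}:=Y_k\setminus C_k$. Let $\pi_k$ be the first entrance map to $C_k\cup P_k$. Then $\pi_k(\sigma x)=\pi_k(x)$ unless $x\in C_k$, and the sets $C_k$ are pairwise disjoint. Each power of $\sigma$ agrees locally with elements of Thompson's group $V$, so Lemma \ref{crit} applies.
\end{proof}

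Since $E_t$ is purely infinite, Theorem \ref{main} and Proposition \ref{tail} show that $R_0$ is orbit equivalent to $E_t$. Together, they prove the theorem stated in the introduction.

\begin{corollary}\label{prod}
Let $R_1$ be the orbit relation of a minimal action, and let $R_2$ be tail equivalence on an infinite irreducible one-sided shift of finite type. Then $R_1\times R_2$ is orbit equivalent to $E_t$ if and only if $R_1$ embeds into $E_0$. In particular, every non-empty finite product of relations such as $R_2$ is orbit equivalent to $E_t$.
\end{corollary}

\begin{proof}
Replacing the $i$-th symbol by the word $1^i0$ embeds $R_2$ into $E_t$, and hence into $E_0$. So $R_1\times R_2$ embeds into $E_0$ if and only if $R_1$ does. The relation $R_2$ is purely infinite (\cite[Lemma 6.1]{Mat15}). Given a clopen box $V_1\times V_2$, move the first factor into $V_1$ in finitely many pieces, and use disjoint subsets of $V_2$ for the different pieces. This shows that the product is purely infinite.
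\end{proof}

For instance, $E_t^n$ is the orbit relation of $nV$, and the orbit relation of a free group on its boundary is tail equivalence on reduced words.

\begin{example}
Consider the odometers $\Z\rtimes\Z/2\Z\curvearrowright\varprojlim\Z/n_i\Z$ of \cite{Sca}, generated by $x\mapsto x+1$ and $x\mapsto-x$. Choose pairwise disjoint non-empty clopen sets $C_k$ with $C_k=-1-C_k$. Let $e_k(x)$ be the first of $x,x+1,\dots$ which lies in $C_k$. Then $e_k(-x)=\iota_k(e_k(x))$, where $\iota_k$ is an involution of $C_k$ given locally by reflections. It has finitely many fixed points (\cite[Lemma 3.2]{Sca}).

Choose an open fundamental domain for $\iota_k$ on the complement of these points. Let $\pi_k(x)$ be whichever of $e_k(x)$ and $e_k(-x)$ lies in this domain, or their common value if they are equal. Then $\pi_k$ is continuous, $\pi_k(-x)=\pi_k(x)$, and $\pi_k(x+1)=\pi_k(x)$ unless $x\in C_k$. By Lemma \ref{crit}, the orbit relation embeds into $E_0$.

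By \cite{Sca}, these odometers have torsion-free K-theory and $2$-torsion in homology. The shift with matrix $\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$ has $H_0\simeq H_1\simeq K_0\simeq K_1\simeq\Z$. By the K\"unneth theorems, the product of the two groupoids violates the HK conjecture. By Corollary \ref{prod}, it is orbit equivalent to the Cuntz groupoid, whose homology and K-theory vanish.
\end{example}

\section{Free actions without invariant measures}\label{free}

Let $\G\curvearrowright X$ be a free action. A proper right-invariant metric on $\G$ gives a metric on each orbit, and in this section all distances refer to it. The \emph{$r$-components} of a set are the classes generated by its pairs of points at distance at most $r$. The action has \emph{dynamic asymptotic dimension} at most $d$ (\cite{GWY}) if, for every $r$, there is a clopen cover $U_0,\dots,U_d$ of $X$ such that the $r$-components of each $U_i$ are uniformly bounded. CEERs are now taken in the transformation groupoid.

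The embedding in the next proof is a clopen version of the argument for hyperfiniteness in \cite{CJMST}.

\begin{theorem}\label{dad}
Every free minimal action on the Cantor set with finite dynamic asymptotic dimension and no invariant probability measure is orbit equivalent to $E_t$.
\end{theorem}

\begin{proof}
Let $d$ be the dimension. We first check pure infiniteness. Given a non-empty clopen set $V$, we claim that there is a finite symmetric $K\subset\G$ with $|KF\cap V|\geq|F|$ for every finite $F\subset X$.

By minimality, $LV=X$ for some finite $L\subset\G$. For any finite $S\subset\G$ containing $e$, we then have $|S^nF|\leq|L|\,|L^{-1}S^nF\cap V|$. If the claim fails, then for all $S$ and $n$ there is a non-empty $F$ with $|S^nF|\leq|L||F|$. So $|S^{j+1}F|\leq|L|^{1/n}|S^jF|$ for some $j<n$. A limit of uniform measures on such sets $S^jF$ is invariant, which is a contradiction.

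Now split $V$ into non-empty clopen sets $V_0,\dots,V_d$, and take $K$ as in the claim for all of them. Let $r$ exceed the lengths of the elements of $K^2$, and take a cover $U_0,\dots,U_d$ for $r$. By Hall's theorem, each $r$-component of $U_i$ can be injected into $V_i$ by elements of $K$. Distinct components have disjoint images. A tower partition makes the choices locally constant. Hence the action is purely infinite.

Next, we construct clopen covers $V^k_0,\dots,V^k_d$ and CEERs $H^k_0,\dots,H^k_d$, with each $H_i^1$ the diagonal. Let $D$ bound the diameters of the classes of all the $H_i^k$. Take a cover $U_0,\dots,U_d$ for $r=2k+3D$, and put $V_i^k:=H_i^k[U_i]$. The $(2k+D)$-components of $V_i^k$ are uniformly bounded. Let $H_i^{k+1}$ be generated by $H_i^k$ and by the pairs at distance at most $k$ with at least one point in $V_i^k$. Along a chain of such pairs, consecutive visits to $V^k_i$ are at distance at most $2k+D$. So $H_i^{k+1}$ is again a CEER.

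Consider a pair at distance at most $k$ which is separated by $V_i^k$, in the sense that exactly one of its points lies in this set. The pair belongs to $H_i^{k+1}$, so no $V_i^l$ with $l>k$ separates it. Thus each pair in the orbit relation is separated by only finitely many of the sets $V_i^k$.

Let $F_k$ be generated by the pairs at distance at most $k$ which are separated by none of $V_0^k,\dots,V_d^k$. Each class lies in a $k$-component of some $V_i^k$, so $F_k$ is a CEER. Every pair in the orbit relation lies in $F_k$ for all large $k$. Let $\pi_k$ be the retraction along $F_k$ onto a clopen transversal. Then Lemma \ref{crit} and Theorem \ref{main} apply.
\end{proof}

For free groups, amenability of the action implies finite dimension. The idea of orienting edges by means of the almost invariant measures is due to Naryshkin and Vaccaro (\cite{NV}), who work in the Borel setting.

\begin{theorem}
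Every free minimal amenable action of a non-abelian free group of finite rank on the Cantor set is orbit equivalent to $E_t$.
\end{theorem}

\begin{proof}
An amenable action of a non-amenable group has no invariant probability measure. By Theorem \ref{dad}, it suffices to show that the dimension is at most $3$.

With the word metric, the orbits are trees. Fix $s\geq1$ and put $r:=4s$. By amenability, there are finitely supported probability measures $m_x$ on the orbit of $x$, locally constant as measures on the group, such that $m_x$ and $m_y$ differ by at most $0.01$ on every set whenever $x$ and $y$ are within distance $10r$.

Each edge divides its tree into two sides. Call the edge \emph{balanced} if both sides have $m_x$-mass greater than $0.45$ for one of its endpoints $x$. The balanced edges in a ball of radius $10r$ lie on a geodesic, since there cannot be three disjoint half-trees of mass greater than $0.44$. Every other edge has a side of mass at least $0.55$ for both endpoints, and we orient it towards that side.

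By a greedy construction, choose a maximal clopen family $\mathcal D$ of balanced edges at mutual distances greater than $2r$. The remaining balanced edges form disjoint paths, where we count an isolated vertex as a path. These paths have length at most $4r+2$. Indeed, a middle edge of a longer path would be within $2r$ of an edge of $\mathcal D$. That edge would lie on the same geodesic, and hence on the path.

At most one oriented edge leaves each path, since two would give disjoint half-trees of mass greater than $1/2$. Orient the path towards the origin of this edge or, if there is none, towards a vertex chosen in a locally constant way. Now every edge outside $\mathcal D$ is oriented, and each vertex $x$ has at most one outgoing edge. Let $f(x)$ be its endpoint, or $f(x):=x$ if there is none.

Take a finite clopen coloring of $X$ in which distinct points within distance $8r$ have different colors. Let $C$ consist of the fixed points of $f$ and of the points $x$ such that $x,f(x),\dots,f^{8r}(x)$ are distinct and $f^{4r}(x)$ has the least color among them. Every $f$-orbit enters $C$ in bounded time, as one sees by moving repeatedly along a long orbit segment to a nearby point of smaller color. Two non-fixed points of $C$ on an $f$-orbit are more than $4r$ steps apart. Let $p(x)$ be the first point of $C$ on the $f$-orbit of $f^{2r}(x)$.

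A ball of radius $r$ contains at most one edge of $\mathcal D$. So it is a union of at most two subtrees made of oriented edges. If $x$ and $y$ lie in one of them, then $f^{2r}(y)=f^j(x)$ for some $0\leq j\leq4r$. Hence $p$ takes at most two values on each subtree, and at most four on the ball. Writing $B(x,t)$ for balls in the orbit, we see that the clopen sets
\[
U_j:=\{x:p(B(x,js))=p(B(x,(j+1)s))\},\qquad j=0,1,2,3,
\]
cover $X$. The set $p(B(x,js))$ is constant on each $s$-component of $U_j$, and $p$ moves points a bounded distance. Therefore these components are uniformly bounded.
\end{proof}

\end{document}
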